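# A power saving over the Luo–Sarnak bound for the spectral exponential sum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the modular group we prove $\sum_{t_j\le T}X^{it_j}\ll T^{29/24}X^{13/96+\varepsilon}$. This improves the Luo–Sarnak bound for $T>X^{1/4}$. It lowers the exponent in the prime geodesic theorem from $9/13$ to $83/120$, and from $29/42$ to $167/242$ given the zero-free half-plane $\Re s>7/8$. We also sharpen the known bounds for large $T$ and under GRH.

## 1. Introduction

Let $\frac14+t_j^2$ be the cuspidal eigenvalues of $\Gamma=PSL_2(\mathbb Z)$, and let $\Psi_\Gamma$ be the Chebyshev function for its closed geodesics. For $T\ge2$ and $X\ge10$ put
$$S(T,X)=\sum_{0<t_j\le T}X^{it_j},\qquad \mathcal E(X)=\Psi_\Gamma(X)-X.$$

### Previous results

Luo and Sarnak [LS] proved
$$S(T,X)\ll T^{5/4}X^{1/8}\log^2T.\tag{1}$$
Let $\theta=\frac16+\varepsilon$ be the subconvexity exponent for real characters. Balkanova and Frolenkov [BF] proved
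$$S(T,X)\ll \max\big(X^{1/4+\theta/2}T^{1/2},\,X^{\theta/2}T\big)\log^3T,\tag{2}$$
$$S(T,X)\ll T\log^2T\quad\text{if}\quad T>X^{1/2+7\theta/6}/\|X^{1/2}+X^{-1/2}\|.\tag{3}$$

The exponent $25/36$ for $\mathcal E(X)$, due to Soundararajan and Young [SY], was lowered in 2026 to $0.6935\ldots$ by Acosta Reche [AR] and to $9/13$ by Kaneko [K]. Kaneko's key estimate [K, Lemma 4.1] is
$$\mathcal E(x+u)-\mathcal E(x)\ll x^\varepsilon\big(x^{3/8}u^{5/12}+x^{1/12}u^{5/6}\big)\qquad(\sqrt x\le u\le x/2).\tag{4}$$
If quadratic Dirichlet $L$-functions have no zeros in $\Re s>\sigma$, then by [AR, Appendix] and [K, §5],
$$\mathcal E(x+u)-\mathcal E(x)\ll x^{1/2+\varepsilon}(u/\sqrt x)^{1/(3-2\sigma)}\qquad(x^{1/2+\varepsilon}\le u\le x^{1-\varepsilon}).\tag{5}$$
This gives the exponent $\frac12+\frac1{7-2\sigma}$. The half-plane $\sigma=7/8$ of [O] yields $29/42$. Its refinements [Li, XS] change this exponent by less than $10^{-5}$.

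Through the trace formula (§6), estimate (4) implies
$$S(T,X)\ll X^\varepsilon\big(T^{7/12}X^{7/24}+T^{1/6}X^{5/12}\big)\qquad(T\le X^{1/2}).\tag{6}$$
Likewise (5) with $\sigma=7/8$ gives $S(T,X)\ll T^{1/5}X^{2/5+\varepsilon}$ in this range. I count both as known. All these advances on $\mathcal E(X)$ use (1) unchanged.

### New results

**Theorem 1.** Unconditionally, $S(T,X)\ll_\varepsilon T^{29/24}X^{13/96+\varepsilon}$.

This saves $(T^4/X)^{1/96}$ over (1). It beats (1), (2) and (6) simultaneously for $X^{1/4}<T<X^{27/100}$. For $X^{1/4}<T<X^{127/484}$ it also beats $T^{1/5}X^{2/5}$. These ranges govern the prime geodesic theorem.

**Corollary 2.** Unconditionally, $\mathcal E(X)\ll X^{83/120+\varepsilon}$. If quadratic Dirichlet $L$-functions have no zeros in $\Re s>\sigma$, where $5/6<\sigma<1$, then
$$\mathcal E(X)\ll X^{\frac12+\frac{23}{156-40\sigma}+\varepsilon}.$$

**Theorem 3.** Unconditionally, $S(T,X)\ll(T+X^{1/2}\log X)\log^2(TX)$. In particular the bound in (3) holds for all $T\ge X^{1/2}\log X$, with no Diophantine condition on $X$.

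**Theorem 4.** Assume GRH for real Dirichlet characters. For each $\delta>0$ we have $S(T,X)\ll_\delta T^{1/2}X^{1/4}(\log X)^{O_\delta(1)}$ when $T\le X^{1/2-\delta}$. Moreover $\mathcal E(X)\ll X^{2/3}(\log X)^{O(1)}$.

| Input | Previous bound for $\mathcal E(X)$ | This paper |
|---|---|---|
| none | exponent $9/13=0.69230\ldots$ | $83/120=0.69166\ldots$ |
| no zeros in $\Re s>7/8$ | exponent $29/42=0.69047\ldots$ | $167/242=0.69008\ldots$ |
| GRH | $X^{2/3+\varepsilon}$ | $X^{2/3}(\log X)^{O(1)}$ |

According to [G, §6.2], L. Alpöge announced a proof of GRH in November 2026. I have not examined it. If it is confirmed, then (2) with $\theta=\varepsilon$ supersedes Theorem 1 and Corollary 2. Theorems 3 and 4 would then remain improvements, and both would be unconditional.

### Method

The new ingredient is Proposition 7, which beats Weil's bound on average. We embed a sum of Kloosterman sums in a family by positivity and apply Poisson summation twice. This produces a bilinear form over Farey fractions. Locally that form is a tensor product, and one factor is controlled by additive energy.

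The first Poisson step resembles one used by Herman [Her]. Using additive energy in this way is an idea from the fractal uncertainty principle of Dyatlov and Zahl [DZ]. Theorem 3 is a direct application of the trace formula and may be known to experts. Theorem 4 adapts Soundararajan's moment method [So].

We write $e(x)=e^{2\pi ix}$. A smooth function is *tame* if it and each of its derivatives are $O(1)$, uniformly in all parameters.

## 2. A bilinear inequality

Fix compact intervals $I\subset I'\subset(0,\infty)$, with $I$ in the interior of $I'$. Let $V$ and $\psi$ be tame on $I'^3$. Assume that $V$ is supported in $I^3$, that $\psi$ is real, and that $|\partial_{s_1}\partial_{s_2}\psi|\gg1$. Let $D$ be sufficiently large, with $D^4\ll T$, and put
$$\Phi(v,s_1,s_2)=2Tv^{-1/2}(s_1-s_2)+D^3\psi(v,s_1,s_2).\tag{7}$$
Let $\mathcal A\subset\mathbb R$ be locally finite. For $x\in\mathcal A$, let $E(x)$ count the quadruples $(x_0,x_1,x_2,x_3)\in\mathcal A^4$ with
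$$|x_i-x|\le D^2/T,\qquad|x_0+x_3-x_1-x_2|\le D/T.$$

**Lemma 5.** Let $\beta_1,\beta_2$ be finitely supported on $\mathcal A\times I$, with each $\beta_i(x,\cdot)$ supported on a $T^{-1}$-separated set. Put $\|\beta\|^2=\sum_{x,s}E(x)^{1/4}|\beta(x,s)|^2$. Then
$$B:=\sum_{x_1,s_1,x_2,s_2}\beta_1(x_1,s_1)\beta_2(x_2,s_2)\,(Ve(\Phi))(x_1-x_2,s_1,s_2)\ll TD^{-3/8}\|\beta_1\|\|\beta_2\|.$$

*Proof.* For $u,\sigma\in\mathbb R^2$, let $B(u,\sigma)$ be the part of $B$ in which
$$x_i=u_i+a_iD^2/T,\qquad s_i=\sigma_i+z_i/D,\qquad|a_i|,|z_i|\le\tfrac12.$$
Then
$$B=(T/D)^2\iint B(u,\sigma)\,du\,d\sigma.\tag{8}$$
Put $v_0=u_1-u_2$. We need only consider centres $(v_0,\sigma_1,\sigma_2)$ within $O(1/D)$ of $I^3$.

*Step 1: linearisation.* Regard $\Phi$ as a function of $a_1,z_1,a_2,z_2$. Since $D^4\ll T$, its derivatives of order at least three are $O(1)$. At the centre,
$$\Phi_{z_1z_2}=D\gamma,\qquad\Phi_{a_1z_2},\ \Phi_{a_2z_1}=Dv_0^{-3/2}+O(1),\qquad\Phi_{a_1a_2}=O(1),$$
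where $\gamma=\psi_{s_1s_2}(v_0,\sigma_1,\sigma_2)$. Put $c=v_0^{-3/2}/\gamma$ and $w_i=z_i+ca_i$. Also put
$$\Phi_1=\Phi(x_1-u_2,s_1,\sigma_2),\qquad\Phi_2=\Phi(u_1-x_2,\sigma_1,s_2).$$
Taylor's formula gives
$$Ve(\Phi)=U(a_1,z_1,a_2,z_2)\,e(\Phi_1)\,e(\Phi_2)\,e(D\gamma w_1w_2)\,e(-D\gamma c^2a_1a_2)$$
with $U$ tame.

Cut $U$ off smoothly and expand it in a Fourier series. Its coefficients are $\ll(1+|\mathbf n|)^{-5}$, uniformly in the centre. Up to a unimodular constant, each mode multiplies $\beta_1$ and $\beta_2$ by unimodular functions independent of the centre. So it suffices to bound the integral of $|B_0(u,\sigma)|$, where $B_0$ is the sum with $U=1$.

*Step 2: a tensor product.* Fix $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on the range of the $w_i$, and put
$$K=\Big(1+\frac{\partial_{w_1}}{2\pi D}\Big)\Big(1+\frac{\partial_{w_2}}{2\pi D}\Big)\big[\chi(w_1)\chi(w_2)e(D\gamma w_1w_2)\big].$$
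This is a sum of $O(1)$ kernels $f(w_1)g(w_2)e(D\gamma w_1w_2)$ with $f,g$ bounded. By Plancherel, $K$ and its Fourier transform $\widehat K$ define operators on $L^2(\mathbb R)$ of norm $\ll D^{-1/2}$. Fourier inversion gives
$$B_0=\sum_{x_1,x_2}e(-D\gamma c^2a_1a_2)\iint\widehat K(\xi_1,\xi_2)\prod_{l=1}^2\frac{e(ca_l\xi_l)f_l(x_l,\xi_l)}{1+i\xi_l/D}\,d\xi_1d\xi_2,$$
where
$$f_l(x_l,\xi)=\sum_{s_l}\beta_l(x_l,s_l)e(\Phi_l+\xi z_l).$$
All sums here are restricted to the box.

Let $\mathsf M$ be the matrix $(e(-D\gamma c^2a_1a_2))_{x_1,x_2}$. Then
$$\|\mathsf M\|^4\le\operatorname{tr}(\mathsf M\mathsf M^*)^2=\sum e\big(-D\gamma c^2(a_1-a_1')(a_2-a_2')\big).$$
The double large sieve [BI, Lemma 2.4] states that, for finite real sequences with $|p|\le P$ and $|q|\le Q$,
$$\Big|\sum_{p,q}e(pq)\Big|^2\ll(1+PQ)\,\#\{|p-p'|\le Q^{-1}\}\,\#\{|q-q'|\le P^{-1}\}.$$
Apply it with $P=C$ and $Q=CD$ for a large constant $C$. Since $|\gamma c^2|\asymp1$, we get $\|\mathsf M\|^8\ll D\,E(x_1)E(x_2)$ for any $x_1,x_2$ in the two windows. The norm of a tensor product is the product of the norms, so
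$$|B_0|\ll D^{-3/8}(\Sigma_1\Sigma_2)^{1/2},\qquad\Sigma_l=\sum_{x_l}E(x_l)^{1/4}\int\frac{|f_l(x_l,\xi)|^2}{1+\xi^2/D^2}\,d\xi.\tag{9}$$

*Step 3: averaging.* In $\Sigma_1$, integrate first over $u_2$, that is, over $v=x_1-u_2$. The function $\Phi(v,s,\sigma_2)-\Phi(v,s',\sigma_2)$ has $v$-derivative of size $\asymp T|s-s'|$. Its higher derivatives are $\ll T|s-s'|$. Inserting a smooth majorant and integrating by parts gives
$$\int|f_1(x_1,\xi)|^2du_2\ll\sum_{s,s'}\frac{|\beta_1(x_1,s)\beta_1(x_1,s')|}{(1+T|s-s'|)^2}\ll\sum_s|\beta_1(x_1,s)|^2,$$
with $s,s'$ in the window about $\sigma_1$.

The integrations over $\xi,u_1,\sigma_1,\sigma_2$ contribute $O(D)$, $D^2/T$, $1/D$ and $O(1)$ respectively. Hence $\iint\Sigma_1\ll D^2T^{-1}\|\beta_1\|^2$, and similarly for $\Sigma_2$. The lemma follows from (8), (9) and Cauchy–Schwarz. ∎

## 3. Local additive energy of Farey fractions

**Lemma 6.** Let $\mathcal F$ be the set of rationals with denominator in $[R/C,CR]$. Let $k>0$ and $D\ge1$. Let $E(\omega)$ count the quadruples in $\mathcal F^4$ with
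$$|\omega_i-\omega|\le k/R^2,\qquad|\omega_0+\omega_3-\omega_1-\omega_2|\le k/(DR^2).$$
Then
$$\sum_{\omega\in\mathcal F\cap[0,1)}E(\omega)\ll_CR^2(1+k^2+k^4/D)\log(2+k)+k^5.$$

*Proof.* Points of $\mathcal F$ are $\gg R^{-2}$ apart. So the sum is $\ll(1+k)\mathcal N$, where $\mathcal N$ counts quadruples satisfying the second condition together with $\omega_0\in[0,1)$ and $|\omega_i-\omega_0|\le2k/R^2$.

Write $\omega_0=x/r$ and $Y_i=r^2(\omega_0-\omega_i)$. Then $f=Y_1+Y_2-Y_3$ satisfies $|f|\le C^2k/D$. By spacing, the quadruples with $Y_3=0$ or $\min(|Y_1|,|Y_2|)\le10C^2k/D$ number
$$\ll R^2(1+k)(1+k/D)^2\ll R^2(1+k+k^3/D).$$

For the others, choose $g=\begin{pmatrix}x&*\\r&y\end{pmatrix}\in SL_2(\mathbb Z)$ with $0\le y<r$. The fraction $\alpha=y/r\in\mathcal F$ determines $\omega_0$. Write $\omega_i=gz_i$, where $z_i\in\mathbb Q$ has denominator $q_i$. Then $Y_i=(z_i+\alpha)^{-1}$, and $\omega_i$ has denominator $rq_i|z_i+\alpha|$. Therefore
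$$|z_i+\alpha|\asymp1/q_i,\qquad q_i\ll k.$$
By symmetry assume $q_1\le q_2$. Then $q_3\ll q_2$.

Fix $z_1,z_2,z_3$ and let $\alpha$ be real. The conditions on $\alpha$ define $O(1)$ intervals. On them,
$$|f'(\alpha)|=|Y_3^2-Y_1^2-Y_2^2|=|2Y_1Y_2-2f(Y_1+Y_2)+f^2|\gg q_1q_2.$$
So they contain $\ll1+R^2k/(Dq_1q_2)$ points of $\mathcal F$.

Given $q_1$ and $q_2$, there are $O(q_1)$ choices for $z_1$. There are then $O(q_2/q_1)$ choices for $z_2=z_1+O(1/q_1)$, and $O(q_2)$ choices for $z_3=z_2+O(1/q_3)$. These quadruples therefore number
$$\ll\sum_{q_1\le q_2\ll k}q_2^2\Big(1+\frac{R^2k}{Dq_1q_2}\Big)\ll k^4+\frac{R^2k^3}D\log(2+k).$$
Multiplying by $1+k$ gives the lemma. ∎

## 4. Sums of Kloosterman sums

Let $H,M,T\ge1$ and $Q=HM$. Let $w$ be tame and supported in $[\frac12,2]$. Let $b_m$ be arbitrary coefficients supported on $[M,2M]$, with $|b_m|\le1$. Put $\phi(x)=w(Hx)e(THx)$ and
$$\mathcal K=\sum_mb_m\sum_{q\ge1}S(1,m^2;q)\,\phi(m/q).$$
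Weil's bound gives $\mathcal K\ll MQ^{3/2+\varepsilon}$.

**Proposition 7.** Suppose $M\le\min(T^{3/4},HT^{-1/4})$. Let $Z$ be sufficiently large, with $Z\le T^{3/2}/H$. Then
$$|\mathcal K|^2\ll T^\varepsilon MQ^2\big(H^2Z+T^2Z^{-1/8}+MT^{3/2}Z^{-7/24}+M^2TZ^{-13/24}\big).$$

*Proof.* All parameters are bounded by powers of $T$, and $T$ is large.

*Step 1: a bijection.* Fix $j\ge1$ and consider the following two sets.

- (a) Triples $(\ell,a_1/q_1,a_2/q_2)$, where $\ell\ge1$ and the reduced fractions satisfy $a_1q_2-a_2q_1=j$. The fractions are taken up to a common integer translation.
- (b) Triples $(u,c_1,c_2)$, where $u\in(\mathbb Z/j)^\times$, $c_1,c_2\ge1$ and $c_2\equiv uc_1\pmod j$.

Given the fractions, there are unique $g_i=\begin{pmatrix}a_i&*\\q_i&d_i\end{pmatrix}\in SL_2(\mathbb Z)$ such that
$$g_1^{-1}g_2=\begin{pmatrix}u&*\\j&\bar u\end{pmatrix},\qquad0\le u,\bar u<j.$$
Then $q_2=uq_1+jd_1$ and $q_1=\bar uq_2-jd_2$. Conversely, $u$ and the primitive vector $(q_1,d_1)$ determine the fractions up to translation.

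Every nonzero integer vector is uniquely a positive multiple of a primitive one. So setting $c_i=\ell q_i$ gives a bijection between (a) and (b). Under it,
$$\frac{m_1^2\bar a_1}{q_1}-\frac{m_2^2\bar a_2}{q_2}\equiv-\frac{m_1^2u+m_2^2\bar u}j+\frac{m_1^2c_2}{jc_1}+\frac{m_2^2c_1}{jc_2}\pmod1.\tag{10}$$

*Step 2: positivity.* Put $A=H^2Z$ and
$$F_\ell(n)=\sum_mb_m\sum_qS(n,m^2;q)\,\phi\Big(\frac m{\ell q}\Big).$$
Take an even Schwartz function $W\ge0$, with $W\ge1$ on $[-1,1]$ and $\widehat W$ supported in $[-1,1]$. Since $\mathcal K=F_1(1)$,
$$|\mathcal K|^2\le\sum_{\ell\ge1}\ell^2\sum_{n\in\mathbb Z}W(\ell^2n/A)|F_\ell(n)|^2.$$
Open the Kloosterman sums and apply Poisson summation in $n$. The right side becomes
$$A\sum_{m_1,m_2}b_{m_1}\bar b_{m_2}\sum_\ell\sum_{\substack{a_1/q_1\in\mathbb Q/\mathbb Z\\a_2/q_2\in\mathbb Q}}\widehat W\Big(\frac{Aj}{c_1c_2}\Big)\phi\Big(\frac{m_1}{c_1}\Big)\bar\phi\Big(\frac{m_2}{c_2}\Big)e\Big(\frac{m_1^2\bar a_1}{q_1}-\frac{m_2^2\bar a_2}{q_2}\Big),$$
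where $j=a_1q_2-a_2q_1$ and $c_i=\ell q_i$.

When $j=0$, the sums over $\ell$ and $a_1$ combine into a complete sum modulo $c=c_1=c_2$. These terms contribute
$$\ll A\sum_{c\asymp Q}c\,\#\{m_1,m_2\in[M,2M]:c\mid m_1^2-m_2^2\}\ll T^\varepsilon AMQ^2.$$
This is the first term of the proposition. The terms with $j<0$ are the conjugates of those with $j>0$. It remains to treat $1\le j\ll M^2/Z$.

*Step 3: Poisson summation in the moduli.* Pass to the variables (b) using (10). The lattice $c_2\equiv uc_1\pmod j$ has covolume $j$. Its dual consists of the vectors $(r_2,-r_1)/j$ with $r_2\equiv ur_1\pmod j$.

Apply Poisson summation and substitute $c_i=Hm_i/y_i$. The terms with $j\ge1$ equal
$$AH^2\sum_{j,u}\sum_{m_1,m_2}b_{m_1}\bar b_{m_2}\,e\Big(-\frac{m_1^2u+m_2^2\bar u}j\Big)\sum_{r_2\equiv ur_1\,(j)}\rho\,\mathcal I,\tag{11}$$
where
$$\rho=\frac{m_1m_2}j,\qquad\lambda_1=\frac{Hm_1r_2}j,\qquad\lambda_2=\frac{Hm_2r_1}j,$$
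$$\mathcal I=\iint\widehat W\Big(\frac{Zy_1y_2}\rho\Big)\frac{w(y_1)\bar w(y_2)}{(y_1y_2)^2}\,e(P)\,dy_1dy_2,$$
$$P=Ty_1+\frac{\lambda_1}{y_1}-Ty_2-\frac{\lambda_2}{y_2}+\rho\Big(\frac{y_1}{y_2}+\frac{y_2}{y_1}\Big).$$
The amplitude is tame in $y_1,y_2,\log\rho$.

Suppose first that $r_1=r_2=0$. Put $y_1=y_2(1+t)$, so that $P=Ty_2t+2\rho+\rho t^2/(1+t)$. Split the integral smoothly at $|t|=T^{-3/4}$. For larger $|t|$, integrate by parts in $y_2$. For smaller $|t|$, integrate $e(Ty_2t)$ by parts in $t$, using $\rho\ll M^2\le T^{3/2}$. Each step saves $T^{1/4}$, so these terms are negligible.

Otherwise put $\lambda=\max|\lambda_i|$. Then $\lambda\gg\max|r_i|$, and
$$\rho\le4\lambda M/H\le4\lambda T^{-1/4}.$$
Unless both $\lambda_i$ lie in $[T/8,8T]$, one partial derivative of $P$ is $\gg T+\lambda$ in absolute value throughout the support. Then $\mathcal I\ll_B(T+\lambda)^{-B}$ for every $B$, which is negligible. So we may insert a smooth cutoff to $\lambda_i/T\in[\frac19,9]$. In particular $r_1,r_2\ge1$.

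Apply a smooth dyadic partition $\rho\asymp D^3$. The values of $D$ that occur satisfy
$$Z\ll D^3\ll TM/H\le T^{3/4}.$$
Since $\rho/T$ is small, $P/T$ has a unique critical point in a fixed large box. It is nondegenerate and close to $y_i=(\lambda_i/T)^{1/2}$. Stationary phase with parameters [Hö, §7.7] gives
$$\mathcal I=T^{-1}V_0\,e\big(2\sqrt{T\lambda_1}-2\sqrt{T\lambda_2}+\rho G\big),\qquad G=\sqrt{\frac{\lambda_1}{\lambda_2}}+\sqrt{\frac{\lambda_2}{\lambda_1}}+\frac\rho TG_1.\tag{12}$$
Here $V_0$ and the real function $G_1$ are tame in $\lambda_1/T$, $\lambda_2/T$ and $\rho/D^3$.

*Step 4: back to fractions.* The triple $(u,r_1,r_2)$ is again of type (b). Let $(\ell,\omega_1,\omega_2)$ be the corresponding triple of type (a), with $\omega_i=a_i/q_i$ and $r_i=\ell q_i$. Put
$$R=\frac{MT}{HD^3},\qquad\Delta=\frac{\ell^2M^2}{D^3R^2},\qquad s_i=\Big(\frac{m_iR}{M\ell q_i}\Big)^{1/2},\qquad v=\frac{\omega_1-\omega_2}\Delta.$$
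Direct substitution gives $\lambda_i=Ts_i^2/v$ and $\rho=D^3s_1^2s_2^2/v$. Hence $v,s_1,s_2\asymp1$ and $q_i\asymp R/\ell$. By (10),
$$e\Big(-\frac{m_1^2u+m_2^2\bar u}j\Big)=e\Big(\frac{m_1^2\bar a_1}{q_1}-\frac{m_2^2\bar a_2}{q_2}\Big)\,e\Big(-D^3\,\frac{s_1^4+s_2^4}v\Big).$$
Combine this with (12). Up to a negligible error, (11) equals
$$AH^2\sum_D\frac{D^3}T\sum_{\ell\ll R}B_{D,\ell},\tag{13}$$
where
$$B_{D,\ell}=\sum_{\substack{\omega_1\in\mathbb Q/\mathbb Z\\\omega_2\in\mathbb Q}}\sum_{m_1,m_2}b_{m_1}e\Big(\frac{m_1^2\bar a_1}{q_1}\Big)\,\bar b_{m_2}e\Big(-\frac{m_2^2\bar a_2}{q_2}\Big)\,(Ve(\Phi))(v,s_1,s_2).$$
Here $V$ is tame and compactly supported in $(0,\infty)^3$. The phase $\Phi$ has the form (7), with
$$\psi=\frac{s_1^3s_2+s_1s_2^3-s_1^4-s_2^4}v+\frac{D^3}T\,\psi_1,\qquad\psi_1\text{ tame}.$$
Thus $\psi_{s_1s_2}=3(s_1^2+s_2^2)/v+O(T^{-1/4})\asymp1$.

*Step 5: conclusion.* Let $\mathcal F$ be the set of rationals with denominator $\asymp R/\ell$. Apply Lemma 5 with $\mathcal A=\Delta^{-1}\mathcal F$. For fixed $\omega_i$ the values of $s_i$ are $\gg1/M$ apart, so they are $T^{-1}$-separated. To make the ranges comparable, sum $\omega_1$ over $[0,p)$ with $p=\lceil\Delta\rceil$ and divide by $p$. Then $\omega_2$ also lies in an interval of length $O(p)$. We obtain
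$$B_{D,\ell}\ll TD^{-3/8}M\sum_{\omega\in\mathcal F\cap[0,1)}E(\omega)^{1/4}.$$
Here $E$ is as in Lemma 6, with $R/\ell$ in place of $R$ and with $k=M^2/(TD)$.

By Hölder's inequality and Lemma 6,
$$\sum_\ell|B_{D,\ell}|\ll T^{1+\varepsilon}MR^2D^{-3/8}\Big(1+k^{1/2}+kD^{-1/4}\big(1+(kD/R^2)^{1/4}\big)\Big).$$
The sums over $\ell$ converge, since their terms decay like $\ell^{-2}$ and $\ell^{-3/2}$.

Now $kD/R^2=H^2D^6/T^3\le(D^3/Z)^2$, and $AH^2D^3R^2=Q^2T^2Z/D^3$. So each $D$ contributes to (13)
$$\ll T^\varepsilon MQ^2T^2\Big(D^{-3/8}+\frac M{T^{1/2}}D^{-7/8}+\frac{M^2}TD^{-13/8}\Big).$$
Summing over dyadic $D^3\gg Z$ proves the proposition. ∎

## 5. Proof of Theorem 1 for $T\le X^{27/100}$

In this section $T_0$ denotes the length of the spectral sum. By [LS, §6] (see [BF, Lemma 3.1]),
$$S(T_0,X)\ll\log T_0\,\max_{|\xi|\le2\pi}\Big|\sum_j(Xe^\xi)^{it_j}e^{-t_j/T_0}\Big|+T_0\log T_0.$$
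So it suffices to bound the smoothed sum for $T_0\ll X^{27/100}$. By (1) we may assume $T_0\ge X^{1/4+\varepsilon}$.

Put $\beta=\frac12\log X+\frac i{2T_0}$ and $\varphi(x)=\pi^{-1}\sinh\beta\cdot xe^{ix\cosh\beta}$. Fix a smooth $h$ supported in $[1,2]$ with integral $1$. The Kuznetsov formula and the mean Lindelöf bound of Luo and Sarnak give, for $1\le K\le X$,
$$\sum_jX^{it_j}e^{-t_j/T_0}=\frac{\pi^2}{12K}\sum_nh\Big(\frac nK\Big)\sum_q\frac{S(n,n;q)}q\varphi\Big(\frac{4\pi n}q\Big)+O\Big(X^\varepsilon\Big(\frac{T_0^2}{K^{1/2}}+T_0\Big)\Big).\tag{14}$$
See [LS, §6] and [BF, §§2–3]. Put
$$N=2\Re\cosh\beta\asymp X^{1/2},\qquad L=T_0^2/N,\qquad K=T_0^{1/2}L^{13/24}.$$
Then $T_0^2K^{-1/2}\asymp T_0^{29/24}X^{13/96}$, which is the bound we want.

Apply Selberg's identity $S(n,n;q)=\sum_{\ell\mid(n,q)}\ell\,S(1,n^2/\ell^2;q/\ell)$. The main term of (14) becomes
$$\sum_{m\le2K}\frac{c_m}m\sum_q\frac{S(1,m^2;q)}q\varphi\Big(\frac{4\pi m}q\Big),\qquad c_m=\frac{\pi^2m}{12K}\sum_\ell h\Big(\frac{\ell m}K\Big)\ll1.$$
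Here $\varphi(4\pi x)=4\sinh\beta\cdot xe^{-ax}e(Nx)$ with $a\asymp N/T_0$.

Split dyadically into $M\le m<2M$, and smoothly into $m/q\asymp1/H$. Put $T=N/H$. Each piece is $\ll\mathcal P:=NQ^{-2}|\mathcal K|$, with $\mathcal K$ as in §4. Write $M=\mu K$ and $T=\nu T_0$. Then $\mu\le2$, and the factor $e^{-ax}$ lets us assume $\nu\le X^\varepsilon$.

Weil's bound gives
$$\frac{\mathcal P^2}{T_0^4/K}\ll Q^\varepsilon\mu\nu L^{1/12}.$$
Summing geometrically over $H$, this disposes of all pieces with $\mu\nu\le L^{-1/12}$.

For the remaining $O(\log^2X)$ pieces we have $\mu\ge L^{-1/12}X^{-\varepsilon}$ and $\nu\gg L^{-1/12}$. Take $Z=\mu L^2$. Since $L\ll N^{0.08}$, for small $\varepsilon$ we have
$$M\ll N^{0.314},\qquad N^{1/2}\ll T\ll N^{0.541},\qquad X^\varepsilon\ll Z\ll N^{0.16}.$$
As $H=N/T$, these imply the hypotheses of Proposition 7. It gives
$$\mathcal P^2\ll X^\varepsilon\big(N^2Z/M+T^4Z^{-1/8}/M+T^{7/2}Z^{-7/24}+MT^3Z^{-13/24}\big).$$
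Using $T\le X^\varepsilon T_0$, we conclude that
$$\frac{\mathcal P^2}{T_0^4/K}\ll X^{O(\varepsilon)}\big(1+\mu^{-9/8}L^{-1/4}+\mu^{-7/24}L^{-1/24}+\mu^{11/24}\big)\ll X^{O(\varepsilon)}.$$
This proves Theorem 1 in the stated range. Neither (4) nor (5) has been used. ∎

## 6. Large $T$

Let $g\in C_c^\infty(\mathbb R)$ be even, and put $h(t)=\int g(v)e^{itv}dv$. The Selberg trace formula for $\Gamma$ [Hej, Ch. 11] gives
$$h(\tfrac i2)+\sum_jh(t_j)=\frac1{12}\int_{\mathbb R} t\tanh(\pi t)h(t)\,dt+\int\frac{g(\log y)}{y^{1/2}-y^{-1/2}}\,d\Psi_\Gamma(y)+2\sum_n\frac{\Lambda(n)}ng(2\log n)+\mathcal R,$$
where $\mathcal R\ll|h(0)|+\int|h(t)|\log(2+|t|)\,dt$.

Fix $\chi\in C_c^\infty((-1,1))$ with $\chi(0)=1$, and take
$$g_0(v)=\frac{\chi(v)}{2\pi}\int_0^Te^{-itv}dt,\qquad g(v)=g_0(v-\log X)+g_0(-v-\log X).$$
For $t\ge0$ we then have
$$h(t)=X^{it}\mathbf 1_{[0,T]}(t)+O\big((1+t)^{-3}+(1+|t-T|)^{-3}\big).$$
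There are $O(1+t)$ values $t_j$ in $[t,t+1]$, so $\sum_jh(t_j)=S(T,X)+O(T)$.

The first integral is $O(T)$, the sum over $n$ is $O(T+\log^2X)$, and $\mathcal R\ll T\log T$. Replacing $d\Psi_\Gamma(y)$ by $dy$ in the second integral gives $h(i/2)+O(\log T)$. Hence
$$S(T,X)=\int\frac{g_0(\log(y/X))}{y^{1/2}-y^{-1/2}}\,d\mathcal E(y)+O(T\log T+\log^2X).\tag{15}$$
We also have $|g_0(v)|+T^{-1}|g_0'(v)|\ll T/(1+T|v|)$.

We use the following facts from [SY, §2]. Write $n^2-4=df^2$ with $d$ a fundamental discriminant. Zagier's series is
$$\mathscr L_n(s)=\sum_q\frac{\lambda_q(n^2-4)}{q^s}=L(s,\chi_d)\sum_{ab\mid f}\frac{\mu(a)\chi_d(a)}{a^sb^{2s-1}},$$
and
$$\Psi_\Gamma(y)=2\sum_{3\le n\le y^{1/2}+y^{-1/2}}\sqrt{n^2-4}\,\mathscr L_n(1).\tag{16}$$

*Proof of Theorem 3.* We have $\mathscr L_n(1)\ll\log^2n$. So for $y\asymp X$ the jumps of $\Psi_\Gamma$ have size $\ll X^{1/2}\log^2X$. They are $\gg X^{-1/2}$ apart in $\log y$. In (15), the measure $d\Psi_\Gamma$ therefore contributes $\ll(T+X^{1/2}\log X)\log^2X$. The measure $dy$ contributes $\ll X^{1/2}\log T$. ∎

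*End of the proof of Theorem 1.* Split the integral in (15) into intervals of length $X/T$. On the $l$-th interval from $X$, the integrand has supremum and variation $\ll X^{-1/2}T/(1+l)$. Integrating by parts on each interval gives
$$S(T,X)\ll T\log T\Big(1+X^{-1/2}\sup_{\substack{X/3\le y\le3X\\0\le u\le X/T}}|\mathcal E(y+u)-\mathcal E(y)|\Big)+\log^2X.\tag{17}$$
Insert (4), using the monotonicity of $\Psi_\Gamma$ when $u<\sqrt y$. This gives (6).

For $X^{27/100}\le T\le X^{1/2}$, both terms of (6) are at most $T^{29/24}X^{13/96+\varepsilon}$. For $T\ge X^{1/2}$, Theorem 3 is stronger than Theorem 1. ∎

## 7. Proof of Corollary 2

Iwaniec's explicit formula [I, Lemma 1] states that
$$\mathcal E(x)=2\Re\sum_{0<t_j\le T}\frac{x^{1/2+it_j}}{1/2+it_j}+O\Big(\frac xT\log^2x\Big)\qquad(1\le T\le x^{1/2}\log^{-2}x).\tag{18}$$
As in [SY], take $T=X^{1/2}\log^{-2}X$ and average smoothly over $x\in[X+Y,X+2Y]$. Terms with $t_j>X^{1+\varepsilon}/Y$ become negligible. By Theorem 1 and partial summation, the average of $\mathcal E(x)$ is
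$$\ll X^{1/2+13/96+O(\varepsilon)}(X/Y)^{5/24}.$$

For $Y=X^{73/100}$ this is $X^{83/120+O(\varepsilon)}$. By (4), the difference between the average and $\mathcal E(X)$ satisfies the same bound.

Given the zero-free half-plane, put $\eta=23/(156-40\sigma)$ and $Y=X^{1/2+(3-2\sigma)\eta}$, and use (5) instead. Both errors are then $\ll X^{1/2+\eta+O(\varepsilon)}$. ∎

## 8. Proof of Theorem 4

Put $N=X^{1/2}$ and $H=N/T\ge N^\delta$. Let $J$ be an interval of length at most $H$ whose elements are $\asymp N$. Constants may depend on $\delta$. We first show that
$$\sum_{n\in J}|\mathscr L_n(\tfrac12+it)|\ll H(\log N)^{O(1)}\qquad(|t|\le N).\tag{19}$$

Under GRH, Soundararajan's inequality ([So]; [Ch, Theorem 2.1]) gives, for $z\ge10$,
$$\log|L(\tfrac12+it,\chi_d)|\le\sum_{p\le z}c_p\chi_d(p)+\frac{\log(d(2+|t|))}{\log z}+O(\log\log z).$$
The $c_p$ are real and independent of $d$, and $|c_p|\le p^{-1/2}$. Put $L_n=|L(\frac12+it,\chi_d)|e^{-\omega(f)}$, where $\omega(f)$ is the number of primes dividing $f$.

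Let $C_1\log\log N\le V\le\log N$, with $C_1$ large, and take $z=N^{10/V}$. If $L_n\ge e^V$, then
$$P(n):=\sum_{2<p\le z}c_p\Big(\frac{n^2-4}p\Big)\ge\frac V2.$$
Over a complete period, these Legendre symbols are independent, bounded by $1$, and have mean $-1/p$. Put $k=\lfloor\delta V/30\rfloor$, so that $z^{3k}\le H$. Periodicity and Hoeffding's inequality give
$$\sum_{n\in J}P(n)^{2k}\ll H(C_2k\log\log N)^k+z^{3k},$$
with $C_2$ absolute.

Hence $L_n\ge e^V$ for $\ll H(4C_2/C_1)^k\ll He^{-3V}$ values $n\in J$. Convexity gives $L_n<N$ for large $N$. Therefore $\sum_{n\in J}L_n^2\ll H(\log N)^{O(1)}$.

Finally, $|\mathscr L_n(\frac12+it)|\le\tau(n^2-4)^4L_n$. Shiu's theorem [Sh] gives $\sum_{n\in J}\tau(n\pm2)^{16}\ll H(\log N)^{O(1)}$. Cauchy–Schwarz now proves (19).

Next, Mellin inversion gives
$$\mathscr L_n(1)=\sum_q\frac{\lambda_q(n^2-4)}qe^{-q/H}-\frac1{2\pi i}\int_{(1/2)}\mathscr L_n(s)H^{s-1}\Gamma(s-1)\,ds.$$
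By (19) and the decay of $\Gamma$, the integrals sum over $n\in J$ to $\ll H^{1/2}(\log N)^{O(1)}$. For the series we use the identity from [SY, proof of Lemma 2.3],
$$\lambda_q(n^2-4)=\sum_{l^2c=q}\frac1c\sum_{m\bmod c}S(m^2,1;c)\,e(mn/c).$$
The terms with $m=0$ contribute
$$(|J|+O(1))\sum_{l,c}\frac{\mu(c)}{l^2c^2}e^{-l^2c/H}=|J|+O(H^{1/2}).$$
By Weil's bound, the others contribute $\ll H^{1/2}(\log N)^{O(1)}$. Thus
$$\sum_{n\in J}\mathscr L_n(1)=|J|+O\big(H^{1/2}(\log N)^{O(1)}\big).$$

By (16) and partial summation, the supremum in (17) is $\ll X^{1/2}H^{1/2}(\log X)^{O(1)}$. This proves the bound for $S(T,X)$.

Together with the trivial bound $S(T,X)\ll T^2$, it gives $S(T,X)\ll TX^{1/6}(\log X)^{O(1)}$ for $T\le X^{1/3}$. Applying (18) with $T=X^{1/3}$ gives the bound for $\mathcal E(X)$. ∎
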